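\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\title[K\"ahler hyperbolicity and bounded functions]{A K\"ahler hyperbolic
  surface with Liouville universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Un}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ip}[1]{\langle #1\rangle}
\begin{document}

\begin{abstract}
We construct a K\"ahler hyperbolic smooth complex projective surface whose
universal cover has no nonconstant bounded holomorphic function. In fact
every holomorphic function of sufficiently small exponential growth on the
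cover is constant.
\end{abstract}

\maketitle

\section{Introduction}
A compact complex manifold is K\"ahler hyperbolic if it has a K\"ahler form with a bounded primitive on the universal cover. Gromov isolated this common property of negatively curved K\"ahler manifolds and quotients of bounded symmetric domains, and showed that it produces square-integrable holomorphic forms of top degree on the cover \cite{Gromov}. Yau asks whether negative curvature produces a nonconstant bounded holomorphic function \cite[Problem~38]{Yau}. We consider this question for Gromov's class and give a surface for which the answer is negative.

The recent counterexamples lie outside this class. The manifold of \cite{OAI} has sectional curvature at most \(-1\) but unbounded below, and the cover in \cite{Xia} has negative bisectional curvature but contains compact curves. In the other direction, the universal cover of a K\"ahler hyperbolic manifold has a nonconstant Lipschitz holomorphic function whenever the fundamental group lacks property (T); see \cite{Khelifati}. Our obstruction is an antiholomorphic automorphism at bounded distance from the identity, to which we apply the argument of Lyons--Sullivan and Lin for central deck transformations \cite{LS,LZ}. We find one over an orbifold of elliptic surfaces, whose group is a unitary lattice up to central and finite factors. The Toledo class of the lattice survives on this orbifold. It becomes ample on a suitable complete intersection in a product, and L\'arusson's extension theorem \cite{Larusson} carries the Liouville property to that surface. The fundamental group of the surface contains \(\ZZ^2\), so we do not decide Yau's problem for covers of compact manifolds of negative sectional curvature.

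\section{Main results}
A tilde denotes the universal cover, with distance \(d\) from an invariant length metric and base point \(o\). We call a holomorphic function Lipschitz if \(|f(x)-f(y)|\le C(1+d(x,y))\). On the cover of a compact manifold this means that \(df\) is bounded. We write \(\Phi_j\) for the \(j\)th cyclotomic polynomial.

\begin{theorem}\label{thm:main}
There are a K\"ahler hyperbolic smooth connected complex projective surface \(X\) and a number \(\epsilon>0\) such that every holomorphic function \(f\) on \(\widetilde X\) with \(f(x)=O(e^{\epsilon d(o,x)})\) is constant.
\end{theorem}

\begin{corollary}\label{cor:bounded}
Every bounded holomorphic function on \(\widetilde X\) is constant, so the Carath\'eodory pseudodistance of \(\widetilde X\) vanishes identically. Every pluriharmonic function on \(\widetilde X\) that is bounded above is constant, and every bounded closed holomorphic one-form is zero.
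\end{corollary}

\section{The elliptic family and its orbifold}
Fix an integer \(k=6l-1\) prime to five, and put \(n=2k\). We take \(k\) large enough for the finitely many independence and stability conditions below. Let \(V\) be the space of pairs \(v=(a,b)\) of Laurent polynomials
\[
 a(t)=\sum_{|j|<4l}a_jt^j,\qquad b(t)=\sum_{|j|\le k}b_jt^j,
\]
and let \(\Sigma_v\subset\CC^2\times\CC^*\) be the surface \(y^2=x^3+a(t)x+b(t)\). Let \(\Delta\) be the closure of the set where \(\Sigma_v\) is singular, and put \(\Delta_\pm=\{b_{\pm k}=0\}\). Write \(\Pi\) for the fundamental group of the complement of these three divisors, based at \(v_0=(0,t^k+t^{-k})\). The torus \(T=(\CC^*)^2\) acts with weights \((2,j)\) on \(a_j\) and \((3,j)\) on \(b_j\). The antiholomorphic involution
\[
 \iota:(a_j,b_j)\longmapsto(\bar a_{-j},\bar b_{-j})
\]
normalizes \(T\), fixes \(v_0\), preserves \(\Delta\) and exchanges \(\Delta_\pm\). It is covered by \((x,y,t)\mapsto(\bar x,\bar y,1/\bar t)\).

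Multiplying \(x\) and \(y\) by powers of \(t\) puts the equation in the form
\[
 y^2=x^3+(\alpha_1t+\alpha_2t^2+\cdots)x+\beta_1t+\beta_2t^2+\cdots,
 \qquad \beta_1=b_{-k}.
\]
Off \(\Delta_\pm\) the fibers over \(0\) and \(\infty\) are therefore cuspidal, and their monodromy has characteristic polynomial \(\Phi_6\). Off all three divisors the family is topologically locally trivial.

\subsection*{The lattice}
Let \(L\) be the second homology of the infinite cyclic cover of \(\Sigma_{v_0}\) defined by \(\log t\). It is a module over \(\Lambda=\ZZ[q^{\pm1}]\), where \(q\) is the deck transformation and \(\bar q=q^{-1}\). The group \(\Pi\) preserves the Hermitian form \(\ip{m,m'}=-\sum_j(m\cdot q^jm')q^j\). A root is a vector of square two. A meridian of \(\Delta\) acts by the reflection \(s_r\) in a root \(r\). The map \(t\mapsto1/\bar t\) fixes the unit circle, so \(\iota\) acts by a \(\Lambda\)-linear isometry \(F\) with \(F^2=1\).

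The zeros of \(t^k+t^{-k}\) cut the unit circle into \(n\) arcs. The fiber over a zero is contractible, and the other fibers are once-punctured tori. Retracting to the circle gives \(L=\bigoplus_{i\in\ZZ}L_i\), with one root lattice \(L_i\) of type \(A_2\) for each lifted arc and \(qL_i=L_{i+n}\). For an interval \(I\) with \(m-1\) elements, \(L_I=\bigoplus_{i\in I}L_i\) is the Milnor lattice of \(y^2=x^3+t^m\). We use the following standard facts about these lattices \cite{Ebeling}. For \(|I|=2,3,4\) they are \(D_4,E_6,E_8\). Adjacent summands pair perfectly. For \(|I|=5\) the radical has rank two. If \(6\) divides \(|I|\), then \(L_I\) is even unimodular with \(|I|/3\) orthogonal hyperbolic planes.

Put \(L'=L/\Phi_{20}(q)L\). This Hermitian lattice over \(\ZZ[\zeta_{20}]\) is unimodular. Indeed, complete the fibers and restrict to a large closed annulus. The zero section and the two boundary torus bundles are acyclic for any coefficient ring in which \(1-q\) and \(\Phi_6(q)\) are units, so Poincar\'e duality applies.

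\subsection*{The orbifold}
Jets of \(a,b\) of bounded order at a bounded number of points can be prescribed independently. Outside codimension three the surfaces thus have singularities at worst \(A_1\), \(2A_1\) or \(A_2\), and these are versally deformed. If \(\beta_1=0\ne\alpha_1\), only one simple zero of \(4a^3+27b^2\) approaches \(t=0\), so no singular point does. Near \(\alpha_1=\beta_1=0\ne\beta_2\), solving for a singular point gives one branch \(27\beta_2\beta_1=-\alpha_1^3+\cdots\) of \(\Delta\). Hence, outside codimension three, \(\Delta\cup\Delta_+\cup\Delta_-\) has only normal crossings, ordinary cusps of \(\Delta\), and contacts of order three between \(\Delta\) and \(\Delta_\pm\).

Give \(\Delta\) weight two and \(\Delta_\pm\) weight five. Extracting these roots at a cusp or a contact produces a Du Val singularity of type \(A_2\) or \(E_8\). The canonical smooth stack over the root stack is thus an effective orbifold \(\mathcal V\). Its coarse space is the complement in \(V\) of a set of codimension at least three, and its group is obtained from \(\Pi\) by killing the prescribed powers of the meridians.

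Form the projective quotient \(V/\!/T\) for the character \((1,0)\). Outside large codimension it is the quotient of a free action. We make weighted blow-ups at the images of three points \(v_1,v_2,v_3\), general subject to the following conditions, and at their \(\iota\)-conjugates.
\begin{enumerate}
\item At \(v_1\), the polynomials \(a,b\) vanish at some \(t_0\in\CC^*\) to orders at least six and exactly eight. Their Taylor coefficients of order \(j\) at \(t_0\) receive weights \(16-3j\) for \(j\le5\) and \(24-3j\) for \(j\le7\), respectively.
\item At \(v_2\), the orders are five and eight. The weights are \(20-4j\) for \(j\le4\) and \(30-4j\) for \(j\le7\).
\item At \(v_3\), we have \(\alpha_1=\beta_1=\beta_2=0\). These coefficients receive weights \(1,2,1\).
\end{enumerate}
In each case the remaining coordinates on a slice to the \(T\)-orbit receive weight one. In the first two cases we use the slice \(V_1=\{b_k=b_{-k}=1\}\). Call the resulting normal projective variety \(Z\), and let \(\gamma,\gamma',\delta\in\Pi\) be meridians of the three exceptional divisors. The points satisfying each condition and having no other degeneration form a connected family, so the conjugacy classes of these loops do not depend on the choices.

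Along an exceptional divisor the rescaled equations converge to deformations of a weighted homogeneous surface. The general singular one has a single node, which is smoothed to first order within that family. Outside codimension two in the exceptional divisor, \(Z\) is therefore smooth and the divisors cross normally. Give the exceptional divisors weights \(1,1,20\), and likewise their conjugates. We obtain an orbifold structure on a smooth open set \(Z^\circ\subset Z\) whose complement has codimension at least three. Its group \(G\) is the quotient of \(\pi_1(\mathcal V)\) by \(\pi_1(T)\), by \(\gamma,\gamma',\delta^{20}\), and by their images under \(\iota\).

Embed \(Z\) in projective space so that \(\iota\) becomes complex conjugation. Real linear sections are Zariski dense, so a general real linear section of dimension two lies in \(Z^\circ\) and is transverse to the strata. It defines a proper orbifold surface \(Y\) preserved by \(\iota\). The Lefschetz theorem for the complement of the divisors \cite[Th.~1.1.3]{HammLe} gives \(\pi_1(Y)=G\).

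\begin{lemma}\label{lem:monodromy}
The loops \(\gamma,\gamma'\) act trivially on \(L\), and \(\pi_1(T)\) acts through the scalars \(\pm q^j\). Near \(v_3\) there are a meridian \(\rho\) of \(\Delta_-\) and a meridian of \(\Delta\), with root \(r\), such that
\[
 (\rho-1)(\rho+q^2)=0,\qquad(\delta-1)(\delta+q)=0,
\]
\[
 \delta r=-qr,\qquad\bigl((\rho s_r)^2+q\rho s_r+q^2\bigr)r=0,
\]
after replacing \(q\) by \(q^{-1}\) if necessary.
\end{lemma}
\begin{proof}
The map \(y\mapsto-y\) acts by \(-1\), and a full rotation of \(t\) acts by \(q\). This gives the assertion about \(T\). Each of the other monodromies \(g\) is supported over a small disc in the \(t\)-line, so \((g-1)L\) lies in the image of the homology over that disc. There we compute \(g\) on the weighted homogeneous model.

For \(\gamma\) and \(\gamma'\), the coordinates \((t-t_0,x,y)\) turn by \((3,8,12)\) and \((4,10,15)\) full turns. They act trivially on the Milnor lattices of types \(E_{14}\) and \(E_{13}\). Then \((g-1)L\) is orthogonal to these lattices, and it is zero because they are nondegenerate.

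For \(\rho\), the model is \(y^2=x^3+\alpha_1tx+\beta_1t\), and \((t,x,y)\) turn by \((2,1,3/2)\). The local action is \(-q^2\). For \(\delta\) they turn by \((1,1,3/2)\), giving \(-q\). Finally, near the contact of \(\Delta\) with \(\Delta_-\), the loop in \(\beta_1\) with \(\alpha_1=0\) is the product of the two meridians. Its model is \(y^2=x^3+\beta_1t+\beta_2t^2\), with turns \((1,2/3,1)\). It acts locally by \(q\) times the order-three rotation \(\omega\) of \(x\), and \(1+\omega+\omega^2=0\) on this homology.
\end{proof}

Since \(\Phi_5(-q^2)=\Phi_{20}(q)\), we have
\begin{equation}\label{eq:rho}
 \rho^5-1=\Phi_{20}(q)(\rho-1).
\end{equation}
Thus \(\rho^5\) acts trivially on \(L'\), and so does \(\delta^{20}\). Monodromy descends to
\[
 \varrho:G\longrightarrow\Un(L')/\mu_{20}.
\]

Let \(\Gamma\) be the quotient of \(\pi_1(V_1\setminus\Delta)\) by the squares of meridians and all \(\Pi\)-conjugates of \(\gamma,\gamma',\iota\gamma,\iota\gamma'\). It acts on \(L\). The map \((b_k,b_{-k})\) is a \(T\)-homogeneous fibration over \((\CC^*)^2\), so \(\pi_1(V_1\setminus\Delta)\) is normal in \(\Pi\) with quotient \(\ZZ^2\). The vectors \((3,3)\) and \((k,-k)\) generate this quotient modulo five. Hence \(\Gamma\to G\) is surjective.

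Shrinking the \(i\)th arc, with \(a=0\) and the product of the zeros of \(b\) fixed, creates an \(A_2\) point. Its local group gives a subgroup \(W_i=W_{i+n}\simeq S_3\) of \(\Gamma\), acting by the reflections in the roots of \(L_i\). Disjoint arcs can be shrunk together, so their groups commute. Write \(\Gamma_I\) for the group generated by the \(W_i\) with \(i\in I\).

\begin{lemma}\label{lem:local}
The groups \(W_i\) generate \(\Gamma\). If \(|I|=7\), then \(\Gamma_I\) acts faithfully on \(L_I\).
\end{lemma}
\begin{proof}
At a critical point of \(x^3+ax+b\) we have \(3x^2=-a\) and \(ta'x+tb'=0\). For bounded coefficients in \(V_1\) and large \(|t|\), the last two terms have sizes \(O(|t|^{k-1/2})\) and \(k|t|^k(1+o(1))\). The same holds at zero, so the critical values are locally bounded. Thus \(\Delta\cap V_1\) is finite over the hyperplane \(b_0=0\), and a general line in the \(b_0\)-direction carries the fundamental group. The line through \(v_0\) meets \(\Delta\) at \(b_0=\pm2\), where alternate arcs shrink. The meridians on a nearby general line lie in the local groups at these two points, which proves generation.

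Let \(B\) be the space of pairs of polynomials with \(\deg a\le5\) and \(b\) monic of degree eight, and let \(B^*\) be the part where the affine surface is smooth. The completed surfaces are elliptic K3 surfaces with a fiber of type \(IV^*\) at infinity. Modulo translations of \(t\), the period map identifies the monodromy cover of \(B^*\) with the complement of a locally finite hyperplane arrangement in the punctured cone over the type-IV domain of \(L_I\). This is the description of the \(E_{14}\) deformation space by the Torelli theorem \cite{Looijenga}. At a general point of a hyperplane, either the affine surface acquires one node or the fiber at infinity becomes \(III^*\). The monodromy kernel is therefore normally generated by the scaling loop, the squares of meridians, and the loops about hyperplanes of the second kind.

At a general point of such a hyperplane, the Weierstrass data \((a^0,b^0)\) define a smooth affine surface with \(\deg a^0=5\) and \(\deg b^0\le7\). Nearby data have a small coefficient of \(t^8\), and they are made monic by rescaling. Hence the loop about the hyperplane is homotopic into the image of
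\[
 (\lambda,u)\longmapsto\bigl(u^4a^0(t/\lambda),\ t^8+u^6b^0(t/\lambda)\bigr),
 \qquad 0<|\lambda^8/u^6|\ll1 .
\]
The fundamental group of this region has basis \((3,4),(4,5)\). The corresponding loops have the weights prescribed at \(v_1\) and \(v_2\), and the first is the scaling loop.

Now shrink the seven arcs of \(I\). After rescaling, any compact subset of \(B^*\) embeds in \(V_1\setminus\Delta\) near the resulting point, by prescribing Taylor coefficients. This gives a homomorphism \(\pi_1(B^*)\to\Gamma\), compatible with monodromy, whose image contains \(\Gamma_I\). It sends the two basic loops to conjugates of \(\gamma\) and \(\gamma'\), so it kills the monodromy kernel.
\end{proof}

\section{Eichler groups and a centrality criterion}
In this section \(R\) is a quotient of \(\Lambda\) with the induced involution, in which every element \(c=-\bar c\) has the form \(c'-\bar c'\). This includes \(\Lambda\) and \(\ZZ\). We let \(L\) be any even Hermitian \(R\)-module, possibly degenerate. A vector \(r\) is unimodular if \(\ip{r,L}=R\). A hyperbolic pair consists of isotropic vectors \(e,f\) with \(\ip{e,f}=1\). We write \(M\) for its orthogonal complement. The Eichler group \(U_e\) consists of the maps
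\[
 \xi_e(m,c):w\longmapsto w+\ip{w,e}m-\ip{w,m}e+c\ip{w,e}e,
\]
where \(m\perp e\) and \(c+\bar c=-\ip{m,m}\). One may take \(m\in M\). Then \(U_e\) is a central extension of \(M\), and it acts simply transitively on the partners \(f\) of \(e\). If \(\ip{m,m}\) is an even integer, we omit \(c=-\ip{m,m}/2\). For a root \(r\perp e\) we have \(\xi_e(r)=s_rs_{r+e}\). For a hyperbolic pair \((u,v)\) in \(M\), the swap \(\xi_e(v)\xi_f(u)\xi_e(v)\) sends \((e,f,u,v)\) to \((u,v,-e,-f)\) and fixes their complement. Let \(E(L)\) be generated by all the \(U_e\).

Let \(\mathcal H(L)\) be the complex of sequences of mutually orthogonal hyperbolic pairs. Friedrich proves that it is simply connected once \(L\) contains a sufficiently long such sequence \cite[\S~3]{Friedrich}. The length depends only on the unitary stable rank of \(R\), which is finite here. We assume this condition for \(L\) and for the complements of the boundedly many pairs that we use. Swapping along edges then shows that a group containing \(U_e\) and \(U_f\) is transitive on hyperbolic pairs and contains \(E(L)\).

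\begin{lemma}\label{lem:level}
Let \(N\subset U_e\) be a subgroup normalized by \(E(M)\). Suppose that \(N\) contains some \(\xi_e(ar,c)\), where \(r\in M\) is unimodular and orthogonal to a hyperbolic pair of \(M\). Then \(N\) contains \(\xi_e(abw)\) for all \(b\in R\) and all members \(w\) of hyperbolic pairs of \(M\). If \(a=1\), then \(N=U_e\).
\end{lemma}
\begin{proof}
Let \((u,v)\) be the given pair, and choose \(r'\in M\) orthogonal to it with \(\ip{r,r'}=1\). The commutator with an element \(\xi_u(-\bar br',c_1)\) gives some \(\xi_e(abu,c_2)\) in \(N\). If \((u',v')\) is a further orthogonal pair, the commutator with \(\xi_v(u')\) gives \(\xi_e(abu')\). Transitivity proves the first assertion. The vectors \(w\) span \(M\), since they include \(v\) and its images under \(U_u\), as well as \(u\). Commutators of the \(\xi_e(bw)\) give every \(\xi_e(0,b-\bar b)\).
\end{proof}

The next criterion follows the usual pattern for centrality of \(K_2\), in which one constructs canonical lifts of unipotent radicals; compare \cite{vdK}.

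\begin{lemma}\label{lem:central}
Let \((e,f),(u,v),(u',v')\) be mutually orthogonal hyperbolic pairs, and let \(r\) be a unimodular vector orthogonal to them. Let a group \(Q\) act on \(L\) by isometries. Suppose that \(Q\) is generated by subgroups \(H,Q_M\) and an involution \(\sigma\) with the following properties.
\begin{enumerate}
\item[(a)] \(H\) maps isomorphically onto \(U_e\), and \(\sigma\) maps to \(s_{e+f}\).
\item[(b)] \(Q_M\) fixes \(e,f\), normalizes \(H\), commutes with \(\sigma\), and has image containing \(E(M)\).
\item[(c)] The conjugates of \(\sigma\) generate \(Q\), and one of them lies in \(P=HQ_M\).
\item[(d)] If \(g\in\sigma H\sigma\) lifts \(\xi_f(u)\), then \(g^{-1}hg\in P\) for the lift \(h\in H\) of some \(\xi_e(r,c)\).
\end{enumerate}
Then the kernel of the action is central.
\end{lemma}
\begin{proof}
We keep the notation \(\xi_e,\xi_f\) for the lifts in \(H,\sigma H\sigma\). By (a) and (b), \(Q_M\) acts on both groups through its action on \(M\). In particular its stabilizer of \(u\) commutes with \(g\). So this stabilizer normalizes the group of those \(h\in H\) that fix \(u\) and satisfy \(g^{-1}hg\in P\). By (d) and Lemma~\ref{lem:level}, applied in \(\{u,v\}^\perp\), that group contains all \(\xi_e(m,c)\) with \(m\perp u,v\). Commutators with \(\xi_u(bv')\) supply the multiples of \(u\). Since \(ge=e+u\), we conclude that the stabilizer of \(e+u\) in \(P\) fixes the coset \(gP\).

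Say that a coset \(\eta P\) lies over \(\eta e\). Call two cosets adjacent if they form a translate of \((P,gP)\). By (b), \(P\) is adjacent to \(\xi_f(w)P\) for each member \(w\) of a hyperbolic pair of \(M\). Taking \(w=-u\) shows that adjacency is symmetric. Call a sequence admissible if it consists of first members of mutually orthogonal hyperbolic pairs. The group \(P\) is transitive on admissible sequences of length two, and on those of length three, that begin with \(e\). Indeed \(H\) moves the partner of \(e\) to \(f\), and then (b) applies. By the preceding paragraph, a coset over \(w_0\) has exactly one neighbor over \(w_1\) whenever \((w_0,w_1)\) is admissible. Its neighbors over \(w_1\) and \(w_2\) are adjacent whenever \((w_0,w_1,w_2)\) is admissible. It suffices to check this for \((e,e+u,e+u')\), where it follows from \(\xi_f(u')=\xi_f(u)\xi_f(u'-u)\).

We have thus defined a \(Q\)-equivariant covering of \(\mathcal H(L)\), whose fiber at a pair is the set of cosets over its first member. This covering is trivial. Consider the sheet through \(P\) at \((e,f)\). It is preserved by \(Q_M\). The elements \(\xi_e(u)\) and \(\xi_f(u)\) fix \((u',v')\) and the neighbor of \(P\) over \(u'\), by uniqueness and the triangle property. So they also preserve the sheet. By Lemma~\ref{lem:level}, so do \(H\) and \(\sigma H\sigma\). The group generated by \(Q_M,H,\sigma H\sigma\) is normalized by \(\sigma\), and it equals \(Q\) by (c). The kernel therefore fixes the coset \(P\). It fixes \(f\), so it lies in \(Q_M\) and commutes with \(\sigma\). Being normal, it commutes with all conjugates of \(\sigma\).
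\end{proof}

\section{The orbifold group and its linear image}
We return to the geometric lattice \(L\). We apply Lemma~\ref{lem:central} to a chain of arcs, then to the whole circle, and then to a quotient ring.

\begin{lemma}\label{lem:extend}
Let \(K\) be a root lattice of type \(D_4,D_5\) or \(E_6\) whose Weyl group is given as a subgroup of \(\Gamma\). Let \(K_0\subset K\) have type \(A_2\), and let \(\xi:K_0\to\Gamma\) be a homomorphism equivariant for the Weyl group of \(K_0\). Suppose that, for some root \(r\in K_0\), the lattice \(r^\perp\subset K\) is spanned by roots whose reflections commute with \(\xi(r)\). Then \(\xi\) extends uniquely to an equivariant homomorphism on \(K\).
\end{lemma}
\begin{proof}
These reflections generate the stabilizer of \(r\), so \(\xi\) extends equivariantly to all roots. The Weyl group is transitive on ordered pairs of roots with product \(-1\). For each such pair we therefore have \(\xi(r_1)\xi(r_2)=\xi(r_1+r_2)=\xi(r_2)\xi(r_1)\). Also \(\xi(-r_1)=\xi(r_1)^{-1}\). If \(r_1\perp r_2\), choose a root \(r_3\) not orthogonal to \(r_1\) with \(\ip{r_2,r_3}=-1\). Then \(\xi(r_2)=\xi(r_2+r_3)\xi(r_3)^{-1}\) commutes with \(\xi(r_1)\). Induction on height proves additivity.
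\end{proof}

\begin{proposition}\label{prop:chain}
If \(|I|\le0.9n\), the kernel of the action of \(\Gamma_I\) on \(L\) is central in \(\Gamma\). If moreover \(6\) divides \(|I|\), the image is the group \(\mathrm O^+(L_I)\) generated by all reflections in roots of \(L_I\).
\end{proposition}
\begin{proof}
Consider the interval \([1,m]\), where \(6\) divides \(m\) and \(m<n-1\). A basis of roots of \(L_5\) has the form \(r_1+\pi_1,r_2+\pi_2\). Here \(r_1,r_2\) are roots in \(L_{[1,4]}=E_8\), and \(\pi_1,\pi_2\) form a basis of the radical of \(L_{[1,5]}\). Put \(e=\pi_1\). Choose a basis of roots \(\beta,\beta'\) of \(L_6\) with \(\ip{e,\beta}=0\) and \(\ip{e,\beta'}=1\). Put \(f=\beta'-e\) and \(\sigma=s_{\beta'}\in W_6\). Let \(P\) be generated by \(s_\beta\in W_6\) and the \(W_i\) with \(1\le i\le m\), \(i\ne6\). Their roots span \(e^\perp\) and lie in one \(P\)-orbit. Since \(\xi_e(r_1)=s_{r_1}s_{r_1+e}\), the image of \(P\) contains \(U_e\). For an even unimodular lattice containing \(E_8\) and two hyperbolic planes, \(U_e\) and \(s_{e+f}\) generate \(\mathrm O^+\). This group contains all Eichler groups and is transitive on primitive isotropic vectors \cite[Props.~3.3--3.4]{GHS}. This proves the second assertion.

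For the first, take \(m\) large, with \([1,m]\) containing \(I\) and its two neighbors after renumbering. It suffices to show that the kernel of \(\Gamma_{[1,m]}\) on \(L_{[1,m]}\) is central in that group. By Lemma~\ref{lem:local} and the preceding argument, \(\xi_e\) lifts to a homomorphism \(\xi:e^\perp\cap L_{[1,7]}\to P\cap\Gamma_{[1,7]}\).

Let \(r\in L_7\) be a root. We claim that \(\xi(r)\) lies in the group generated by \(\Gamma_{[1,6]}\) and \(s_r\). Write \(r=r_0+\pi\), where \(r_0\perp L_{[1,6]}\) and \(\pi\in L_{[1,6]}\). The vector \(\pi\) is orthogonal to \(L_{[1,5]}\) and pairs surjectively with \(L_6\), so it is a primitive combination of \(\pi_1,\pi_2\). By transitivity the group contains the reflections in \(r_0+\pi_2\) and \(r_0+\pi_2+e\). Their product is \(\xi(r_0+\pi_2)\), and \(\xi(\pi-\pi_2)\) lies in \(\Gamma_{[1,6]}\). This proves the claim.

Consequently \(\xi(r)\) commutes with the reflection in any root of \(L_8\) orthogonal to \(r\). Each root of \(L_{[7,8]}=D_4\) outside \(L_7\) is \(W_7\)-conjugate to one in \(L_8\). Equivariance now shows that \(\xi(r)\) commutes with the reflections in all roots of \(L_{[7,8]}\) orthogonal to \(r\). Lemma~\ref{lem:extend} extends \(\xi|_{L_7}\) to \(L_{[7,8]}\). Taking \(r\perp\beta\), it extends further to \(\ZZ\beta+L_{[7,8]}=D_5\). Suppose that \(\xi\) is equivariant on \(L_{[i,i+1]}\), with \(\xi(L_i)\subset\Gamma_{[1,i]}\). Then \(\xi(L_i)\) commutes with \(W_{i+2}\), and the lemma extends \(\xi\) to \(L_{[i,i+2]}=E_6\). This defines \(\xi\) on every \(L_i\) with \(7\le i\le m\).

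For \(7\le j\le i\), the group \(\xi(L_i)\) lies both in \(\Gamma_{[1,i]}\) and in the group generated by \(\xi(L_j),W_j,\dots,W_i\). For \(i\ge8\) it follows that \(\xi(L_i)\) commutes with \(s_\beta\), and with every \(W_j\subset P\) for which \(|i-j|\ge2\). Thus the group \(H\) generated by all the values of \(\xi\) is normal in \(P\). The subgroup \(\xi(L_7)\) commutes with these values, and its \(P\)-conjugates generate \(H\). So \(H\) is abelian. It is a quotient of \(e^\perp/\ZZ e\simeq U_e\), which proves (a) of Lemma~\ref{lem:central}.

Let \(Q_M\) be the stabilizer of \(f\) in \(P\), so \(P=H\rtimes Q_M\). It is generated by \(W_8,\dots,W_m\) and by the other generators of \(P\), each corrected by an element of \(H\cap\Gamma_{[1,7]}\). All of these commute with \(\sigma\), the latter by Lemma~\ref{lem:local}. The other end of the chain gives a hyperbolic pair \((u',v')\) in \(M\). The argument of the first paragraph shows that the image of \(Q_M\) contains \(U_{u'}\) and \(s_{u'+v'}\), hence \(E(M)\). This gives (b), and (c) is clear. For (d), take \(r=r_1\) and \(u=\pi_2-\ip{\pi_2,f}e\), which has a partner in \(L_{[1,6]}\) orthogonal to \(e,f\) and \(E_8\). In \(\Gamma_{[1,7]}\) we have \(g^{-1}\xi(r)g=s_rs_{r+e-u}\). This lies in \(\Gamma_{[1,5]}\subset P\), because that group contains \(\xi_{\pi_1}(E_8)\) and \(\xi_{\pi_2}(E_8)\), which move \(r\) to \(r+e-u\).
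\end{proof}

Let \(K\) be the kernel of \(\Gamma\) on \(L\), and let \(K_1\) be its intersection with the center of \(\Gamma\).

\begin{proposition}\label{prop:circle}
The action of \(\Gamma/K_1\) on \(L\) satisfies the hypotheses of Lemma~\ref{lem:central} over \(\Lambda\). In particular \(K/K_1\) is central.
\end{proposition}
\begin{proof}
We work modulo \(K_1\). By Proposition~\ref{prop:chain}, a relation among elements of one \(\Gamma_I\) with \(|I|\le0.9n\) can be checked on \(L\). Recall that \(\Gamma_{I+n}=\Gamma_I\). Any two intervals of total length at most \(0.75n\) lie in such an \(I\) after one is translated by a multiple of \(n\). An Eichler transformation or swap defined by vectors in \(L_I\) will mean its lift in \(\Gamma_I\). Call an interval short if it has at most \(n/100\) elements.

Fix a hyperbolic pair \((e,f)\) in \(L_{[1,6]}\). Put \((e_0,f_0)=(e,f)\) and \((e_3,f_3)=(qe,qf)\). A route consists of hyperbolic pairs \((e_j,f_j)\), \(j=1,2\), each supported in six consecutive summands within distance \(n/20\) of \(jn/3\). Let \(\tau_j\) be the swap from the \((j-1)\)st pair to the \(j\)th, and put \(\eta=\tau_3\tau_2\tau_1\). Thus \(\eta e=qe\). If \(m\in M\) has short support, choose a route orthogonal to \(m\) and an integer \(j\) with \(q^jm\) supported in \([-0.6n,0.6n]\). Set
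\[
 \xi(m)=\eta^j\,\xi_e(q^jm)\,\eta^{-j}.
\]
This element acts on \(L\) as \(\xi_e(m)\).

It does not depend on the route. Indeed any two routes can be compared with a third that is orthogonal to both and to \(m\). The product of the two swaps between orthogonal routes conjugates each \(\tau_j\) to its counterpart and commutes with \(\xi_e(q^jm)\). Nor does it depend on \(j\). If \(m\) is supported in \([0.4n,0.6n]\), then \(\tau_i\) conjugates \(\xi_{e_{i-1}}(m)\) to \(\xi_{e_i}(m)\), so \(\eta\) conjugates \(\xi_e(m)\) to \(\xi_{qe}(m)=\xi_e(q^{-1}m)\). Each of these relations takes place in an interval of length at most \(0.9n\).

Choosing a route that avoids the intervals involved, we obtain two rules. First, \(\xi\) is additive on \(M\cap L_J\) for short \(J\). Second, if \(J\) is short and \(g\in\Gamma_J\) fixes \(e,f\), then
\begin{equation}\label{eq:equivariant}
 g\,\xi(m)\,g^{-1}=\xi(gm)\qquad\text{if }gm=m\text{ or }m\in L_J .
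\end{equation}
Call a vector small if it is supported in at most twenty consecutive summands. The group \(M\) has a \(\ZZ\)-basis of small vectors, since \(e,f\) pair only with translates of \(L_{[0,7]}\). Let \(H\) be generated by the images of this basis under \(\xi\). Let \(Q_M\) be generated by the stabilizers of \((e,f)\) in the \(\Gamma_J\) with \(|J|\le n/200\). By the two rules, \(Q_M\) normalizes \(H\).

We compute commutators in \(H\). Let \(m'\in M\) be small, and let \((u,v)\) be a small hyperbolic pair in \(M\) orthogonal to it. A sequence of short swaps fixing \(e,f,m'\) carries \((u,v)\) into a short interval containing the support of \(m'\). Thus \(\xi(u)\) and \(\xi(v)\) commute with \(\xi(m')\). Now let \(m,m'\) be small, so \(\ip{m',m}=aq^j\) with \(a\in\ZZ\). Choose such a pair \((u,v)\) near \(m\) and orthogonal to both, and put \(g=\xi_u(m)\). Formula \eqref{eq:equivariant} gives
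\[
 \xi(m)=g\,\xi(v)\,g^{-1}\,\xi\bigl(\tfrac12\ip{m,m}u-v\bigr),\qquad
 \xi(m')\,g\,\xi(m')^{-1}=\xi(q^ju)^a\,g .
\]
Since \(g\) commutes with \(\xi(q^ju)\), we get
\[
 [\xi(m'),\xi(m)]=g\,[\xi(q^ju)^a,\xi(v)]\,g^{-1}.
\]
The case \(a=0\) shows that orthogonal small vectors have commuting images. The right side therefore equals \([\xi(q^ju)^a,\xi(v)]\). Taking \((m',m)=(q^ju',v')\) for a nearby orthogonal pair shows that \(z_j=[\xi(q^ju),\xi(v)]\) is independent of the small pair. Hence \(z_j\) is central in \(H\), and \(z_{-j}=z_j^{-1}\), with \(z_0=1\). The \(z_j\) with \(j>0\) generate \([H,H]\), and they map to a basis \(\xi_e(0,\pm(q^j-q^{-j}))\) of the kernel of \(U_e\to M\). It follows that \(H\) maps isomorphically onto \(U_e\).

Let \(\sigma\in\Gamma_{[1,6]}\) be the reflection in \(e+f\). It commutes with each generator of \(Q_M\). For a small pair \((u,v)\) in \(M\) and a small \(m\in M\) orthogonal to it, swapping \((u,v)\) toward \(m\) shows that the image of \(Q_M\) contains \(\xi_u(m)\) and \(\xi_v(m)\). So it contains \(E(M)\). The group generated by \(H\) and \(\sigma\) contains \(\Gamma_{[-5,12]}\), and the other \(W_i\) lie in \(Q_M\). This gives generation and (c). Condition (d) is checked in a single short interval.
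\end{proof}

\begin{proposition}\label{prop:kernel}
The kernel of \(\varrho\) has a finite series of \(\iota\)-invariant normal subgroups of \(G\), each factor of which is finite or centralized by \(G\). The image of \(\Gamma\) in \(\Un(L')\) contains \(\SU(L')\).
\end{proposition}
\begin{proof}
Let \(N\) be the kernel of the map from the linear group \(\Gamma/K\) to the quotient of \(G\) by the image of \(K\). Conjugation by \(\Pi\) preserves \(N\), and \(\rho^5,\delta^{20}\) act trivially modulo \(N\). The loops of Lemma~\ref{lem:monodromy} are supported near \(t=0\), where only two zeros of \(b\) are involved. The remaining zeros supply hyperbolic pairs that are fixed by these loops and orthogonal to \(r\). Let \((e,f)\) be one of them.

The projection of \(N\cap U_e\) to \(M\) contains \((\delta^{20}-1)M\), hence \((q^{20}-1)r\). It also contains the submodule \(M_0\) generated by \((\rho^5-1)M\) under \(\rho\) and \(s_r\). By \eqref{eq:rho}, \(\rho\) acts trivially on \(\Phi_{20}(q)M\) modulo \(M_0\). Thus \(\rho s_r\) acts by \(-1\) on the class of \(\Phi_{20}(q)r\). The last relation of Lemma~\ref{lem:monodromy} gives \(\Phi_6(q)\Phi_{20}(q)r\in M_0\). Put
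\[
 \mathfrak a=\bigl(\Phi_6(q)\Phi_{20}(q),\ q^{20}-1\bigr),\qquad
 R=\Lambda/\mathfrak a\simeq\ZZ[\zeta_{20}]\times\mathbb F_3 .
\]
By Lemma~\ref{lem:level}, \(N\) contains all \(\xi_e(aw)\) with \(a\in\mathfrak a\) and \(w\) in a hyperbolic pair of \(M\). In \(R\) the element \((1-q)^{-1}\) has trace one. Hence every skew element of \(R\) has the form \(c-\bar c\), and every invariant element is a trace. The latter fact shows that every skew element of \(\mathfrak a\) is \(a-\bar a\) with \(a\in\mathfrak a\). So the \(\xi_e(aw)\) generate the kernel of reduction modulo \(\mathfrak a\) on \(U_e\).

Let \(N_0\subset N\) be the normal closure of this kernel. It is independent of \(e\), hence \(\iota\)-invariant. The hypotheses verified in Proposition~\ref{prop:circle} pass to the action of \((\Gamma/K)/N_0\) on \(L\otimes R\). The kernel of that action is central by Lemma~\ref{lem:central}, and it has finite index in the kernel of the map to \(\Un(L')/\mu_{20}\). These groups and \(K_1\subset K\) give the required series in \(G\), since the step \(N_0\) disappears there.

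The image of \(\Gamma\) contains the infinite normal subgroup \(E(L')\) of \(\SU(L')\). It has finite index by the normal subgroup theorem \cite[Ch.~IV]{Margulis}. The special unitary group has rank at least two over the real subfield of \(\QQ(\zeta_{20})\), so its congruence kernel is central \cite{Raghunathan}. That kernel is trivial by the main theorem of \cite{PR}, because the groups at the real places are not simply connected. Hence \(E(L')\) is a congruence subgroup. The quadratic extension is unramified at all finite places and \(L'\) is unimodular. Each local integral group is thus a special linear or unramified special unitary group over a local ring, and is generated by its root subgroups. These lie in the closure of \(E(L')\), so \(E(L')=\SU(L')\).
\end{proof}

\section{The involution and the bounded class}
\begin{proposition}\label{prop:liouville}
Every Lipschitz holomorphic function on \(\widetilde Y\) is constant.
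\end{proposition}
\begin{proof}
Every finite-index subgroup of \(G\) has finite abelianization. Otherwise \(G\) has an infinite virtually abelian quotient. The image of \(\ker\varrho\) has finite index in it, since the lattice \(\varrho(G)\) has property (T). By Proposition~\ref{prop:kernel}, this quotient acts unipotently, hence trivially, on a free abelian normal subgroup of finite index. Transfer then gives \(b_1(G)>0\). This is impossible because \(G\) is generated by involutions.

The isometry \(F\) has determinant \(\pm1\) on \(L'\), and reflections have determinant \(-1\). By Proposition~\ref{prop:kernel}, \(F\) lies in the image of \(\Gamma\). We can therefore lift \(\iota\) to an antiholomorphic automorphism \(z\) of \(\widetilde Y\) whose action \(\alpha\) on \(G\) is trivial modulo \(\ker\varrho\). Descend the series of that proposition. If \(\alpha\) is trivial on a finite-index subgroup modulo one term, then \(g\mapsto g^{-1}\alpha(g)\) takes finitely many values in the next factor. This is clear for a finite factor, and for a central factor the map is a homomorphism. Passing to its zero set at each step, we find that \(z\) commutes with a finite-index subgroup \(G'\) of \(G\). In particular \(z\) has bounded displacement.

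Let \(h\) be a bounded real pluriharmonic function, and put \(c=\sup(h\circ z-h)\). By cocompactness, some \(G'\)-translates of \(h\) converge locally uniformly to a function \(h_\infty\) for which this supremum is attained. The maximum principle gives \(h_\infty\circ z-h_\infty=c\), and iteration forces \(c=0\). The same holds for \(-h\), so \(h\circ z=h\).

If \(f\) is Lipschitz and holomorphic, apply this to the real and imaginary parts of \(f\circ z-f\). We get \(2f\circ z=f+f\circ z^2\). The left side is antiholomorphic and the right side is holomorphic, so \(f\) is constant.
\end{proof}

Embed \(\ZZ[\zeta_{20}]\) in \(\CC\) by \(q\mapsto e^{2\pi i/20}\). The maximal negative subspaces of \(L'\otimes\CC\) form a bounded symmetric domain. Let \(\mathcal L\) be the twentieth power of their determinant line bundle. It is equivariant for the unitary group modulo \(\mu_{20}\), so \(\varrho\) gives a class \(\tau\in H^2(G,\QQ)\), a multiple of the Toledo class.

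\begin{proposition}\label{prop:toledo}
The class \(\tau\) is nonzero, and on \(Z^\circ\) it is a rational divisor class.
\end{proposition}
\begin{proof}
Consider \(\mathcal L\) on the stack \([\mathcal V/T]\). The second rational cohomology of this stack is spanned by the characters of \(T\). Up to codimension two, the stack agrees with the complement of the exceptional divisors in \(Z^\circ\). The Gysin sequence gives the second assertion. For the first, it is enough to show that \(c_1(\mathcal L)\) is not torsion on \([\mathcal V/T]\). The first homology is generated by meridians of orders dividing ten, so otherwise \(\mathcal L^{10}\) would be topologically trivial. We show that the stabilizer of \(v_0\) acts nontrivially on its fiber.

Rotation of \(t\) through \(2\pi/k\) fixes \(v_0\). It lifts to an isometry \(\theta\) of \(L\) with \(\theta^k=q\), shifting the summands by two. For \(\lambda^k=e^{2\pi i/20}\), the \(\lambda\)-eigenspace in \(L'\otimes\CC\) has dimension four. Up to a positive factor, its form is the intersection form of \(y^2=x^3+t+t^{-1}\) twisted by \(\lambda\). Split it into the two eigenspaces of the order-three rotation of \(x\). In either part each \(L_i\) contributes a vector of square two. Adjacent vectors have products of modulus \(2/\sqrt3\), since five consecutive ones span a semidefinite degenerate space. The form on either part therefore has diagonal entries two and determinant
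\[
 4-\tfrac43|1+\kappa\lambda|^2
\]
for some \(\kappa\) of modulus one. As \(\lambda\) varies on the unit circle, the duality argument for \(L'\) shows that the zeros lie among \(1,e^{\pm\pi i/3}\). They are \(2\pi/3\) apart, so \(\kappa=1\). The \(\lambda\)-eigenspace thus has negative index two if \(|\arg\lambda|<\pi/3\), and is positive definite otherwise.

The eigenvalues in this arc are \(\exp(2\pi i(j+1/20)/k)\) with \(|j|\le l-1\). Hence \(\theta\) acts on the fiber of \(\mathcal L^{10}\) by \(\exp(2\pi i\cdot20(2l-1)/k)\). Since \(3(2l-1)=k-2\), this is different from one when \(k>40\).
\end{proof}

\section{Projective realization and proof of the main results}
The following is a form of L\'arusson's extension theorem \cite{Larusson}.

\begin{lemma}\label{lem:larusson}
Let \(B\) be a projective manifold of dimension at least three with an ample class \(A\). There is \(m_0\) with the following property. If \(D\) is a smooth divisor and \(D-mA\) is semipositive for some \(m\ge m_0\), then every Lipschitz holomorphic function on \(\widetilde D\) extends to one on \(\widetilde B\).
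\end{lemma}
\begin{proof}
By Lefschetz, \(\widetilde D\) is the preimage of \(D\) in \(\widetilde B\). Take \(o\in\widetilde D\). Smooth a large multiple of \(d(o,\cdot)\) to a function \(\phi\) with \(d\phi\) and \(dd^c\phi\) bounded, so that functions of linear growth belong to \(L^2(e^{-\phi})\). For large \(m\), the bundle \(\mathcal O(-D)\) with this weight has uniformly negative curvature. The Bochner--Kodaira--Nakano inequality on the complete manifold \(\widetilde B\) makes its \(L^2\) cohomology vanish in degrees zero and one, with an estimate.

Patch local holomorphic extensions of \(f\) by a partition of unity lifted from \(B\). The resulting \(\bar\partial\)-error is a form of linear growth with values in \(\mathcal O(-D)\). Correcting it gives a holomorphic extension \(f_B\in L^2(e^{-\phi})\), with norm bounded in terms of \(|f(o)|\) and \(\sup|df|\). Such an extension is unique by the vanishing in degree zero. For a deck transformation \(g\), the extension of \(f\circ g-f(go)\) is therefore \(f_B\circ g-f(go)\), and its norm is bounded independently of \(g\). Cauchy estimates on a fundamental domain show that \(df_B\) is bounded.
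\end{proof}

\subsection*{A smooth model}
Hu and Wu prove that a smooth connected effective proper Deligne--Mumford stack with projective coarse space receives a map from a smooth projective surface inducing an isomorphism on fundamental groups \cite[Lem.~6]{HuWu}. Let \(S\to Y\) be such a map. Their surface is a complete intersection of ample divisors in a projective bundle, so the map is surjective. We allow ourselves to blow up points of \(S\).

Every Lipschitz holomorphic function \(f\) on \(\widetilde S\) is constant. Indeed the map from \(\widetilde S\) to the normal coarse space of \(\widetilde Y\) is proper and generically finite, with fibers of bounded diameter. The average of \(f\) over the general fibers extends to a Lipschitz holomorphic function, which is constant by Proposition~\ref{prop:liouville}. So \(f\) is bounded. All symmetric functions of its values on the fibers are then constant, and hence so is \(f\).

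Since \(H^2(G,\QQ)\) injects into \(H^2(S,\QQ)\), Proposition~\ref{prop:toledo} makes \(\tau\) a numerically nontrivial divisor class on \(S\), after multiplication by an integer. The curvature of \(\mathcal L\) is a multiple of the invariant K\"ahler form of the symmetric domain, which has a bounded primitive \cite{Gromov}. Pulling back by a smooth equivariant map, we see that \(\tau\) is represented by a form with a bounded primitive on \(\widetilde S\). This property depends only on the cohomology class. It is preserved by linear combinations and by pullback to compact manifolds.

Change the sign of \(\tau\) if necessary so that it has positive degree against some ample class. A general pencil in a high multiple of that class has irreducible members. Blow up its base points to obtain \(S\to\PP^1\), with fiber class \(P\). Then \(\tau\) is relatively ample. For a large integer \(c\), the class \(A_0=\tau+cP\) is ample and \(\tau\cdot A_0>0\).

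\subsection*{The complete intersection}
On \(B=S\times S\), use subscripts for the two pullbacks and put
\[
 \psi=\tau_1+\tau_2,\qquad A=\psi+c(P_1+P_2).
\]
The class \(A\) is ample. Expanding on the two factors and using \(\tau\cdot A_0>0\) and \(\tau\cdot P>0\) gives
\begin{equation}\label{eq:positive}
 \psi\cdot A^3>0,\qquad \psi\cdot A^2\cdot P_i>0\quad(i=1,2).
\end{equation}
Let \(s_i,t_i\) be the sections of \(P_i\) defining the \(i\)th map to \(\PP^1\). For general sections \(u_i,v_i\) of \(m_iA\), set
\[
 D_i=\{u_is_i^{N_i}+v_it_i^{N_i}=0\},\qquad N_i=4cm_i,\qquad X=D_1\cap D_2 .
\]
These are general members of base-point-free systems in the ample classes \(m_iA+N_iP_i\). Thus \(D_1\) and \(X\) are smooth and connected, with fundamental group \(G\times G\). Choose \(m_1\) large enough for Lemma~\ref{lem:larusson} on \(B\), and then \(m_2\) large enough for it on \(D_1\). A Lipschitz holomorphic function on \(\widetilde X\) extends to one on \(\widetilde S\times\widetilde S\), so it is constant.

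We check that \(\psi\) is ample on \(X\). On \(D_i\), the quotient \(u_i/t_i^{N_i}=-v_i/s_i^{N_i}\) is a regular section of \(m_iA-N_iP_i\). Its zero divisor on \(X\) is the curve \(C_i=\{u_i=v_i=0\}\cap D_{3-i}\), which is irreducible by Bertini. By \eqref{eq:positive} we have \(\psi\cdot C_i>0\). In the rational N\'eron--Severi group of \(X\),
\[
 \psi=\frac12A+\frac{C_1}{4m_1}+\frac{C_2}{4m_2}.
\]
So \(\psi\) has positive degree on every other curve as well, and \(\psi^2>0\). It is ample by the Nakai--Moishezon criterion. A K\"ahler form in this class has a bounded primitive on \(\widetilde X\), and \(X\) is K\"ahler hyperbolic.

\subsection*{The growth gap}
Suppose that there are nonconstant holomorphic functions \(f_j=O(e^{\epsilon_jd(o,\cdot)})\) on \(\widetilde X\), with \(\epsilon_j>0\) tending to zero. By Cauchy estimates, \(|df_j|e^{-2\epsilon_jd(o,\cdot)}\) attains a positive maximum at some point \(x_j\). Normalize so that \(f_j(x_j)=0\) and \(|df_j(x_j)|=1\). Then \(|df_j|\le e^{2\epsilon_jd(x_j,\cdot)}\). Translate the \(x_j\) into a compact set and pass to a convergent subsequence. The limit is a nonconstant holomorphic function with bounded differential, which we have excluded. This proves Theorem~\ref{thm:main}.

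\section{Further consequences}
Bounded holomorphic functions are covered by Theorem~\ref{thm:main}. A real pluriharmonic function on the simply connected manifold \(\widetilde X\) is the real part of a holomorphic function \(f\). If it is bounded above, then \(e^f\) is bounded, so \(f\) is constant. A bounded closed holomorphic one-form has a primitive of linear growth, so it vanishes. Corollary~\ref{cor:bounded} follows.

The powers of \(X\) are K\"ahler hyperbolic, and restriction to the factors gives the conclusion of Theorem~\ref{thm:main} for them. There are thus examples in every even complex dimension. Their universal covers have nonzero square-integrable holomorphic forms of top degree \cite{Gromov}. They also have nonconstant bounded harmonic functions, because the deck groups are nonamenable \cite{LS}.

\end{document}
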